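# Closed geodesics on most convex hypersurfaces, and a closing lemma under a lower curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gruber proved that most convex surfaces in $\mathbb R^3$, in the sense of Baire category, have no closed geodesic. We determine what happens in every dimension. Most even-dimensional convex hypersurfaces have no closed geodesic. On most odd-dimensional ones, simple closed geodesics are dense in the unit tangent bundle. The second statement rests on a new closing lemma for geodesic flows, in which the perturbation is small in $W^{2,p}$ and lowers the curvature arbitrarily little.

## 1. Results

Let $\mathcal K^n$ be the space of compact convex bodies with interior points in $\mathbb R^{n+1}$, with the Hausdorff metric. It is a Baire space, and *most* means all outside a meagre set. A *closed geodesic* of $\partial K$ is a nonconstant closed curve that is locally shortest in $\partial K$. It may intersect itself. Most $\partial K$ are $C^1$ (Klee [6]).

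### Previous results

Every smooth $\partial K$ has a closed geodesic, by Birkhoff's theorem. In contrast, Gruber [3] proved in 1991 that for $n=2$ most $\partial K$ have none. Rouyer and Vîlcu [9] treated simple closed geodesics on most Alexandrov surfaces. For each odd $n\ge3$, Cheng [2] constructed a convex hypersurface with a stable closed geodesic. As far as I know, the behaviour of most convex hypersurfaces was undetermined for every $n\ge3$.

The closing problem for geodesic flows goes back to Pugh and Robinson [7, §10]. The best result I know in arbitrary dimension is Rifford's [8]: a $C^1$-small conformal change creates a closed geodesic passing near any given unit vector. Bessa and Torres [1] used it to prove a generic density theorem. A $C^1$ bound gives no control of curvature. On surfaces, Irie [4] creates a closed geodesic near any given *point* by a $C^\infty$-small change.

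### New results

**Theorem A.** *Let $n\ge2$.*

1. *If $n$ is even, then for most $K\in\mathcal K^n$ the boundary $\partial K$ has no closed geodesic.*
2. *If $n$ is odd, then $\partial K$ has a simple closed geodesic for all $K$ in an open dense subset of $\mathcal K^n$. For most $K$, the unit velocity vectors of simple closed geodesics are dense in the unit tangent bundle of $\partial K$.*

**Theorem B.** *Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge2$. Let $v$ be a unit tangent vector, $\varepsilon>0$ and $1\le p<\infty$.*

1. *There is a smooth $u$ with $\|u\|_{C^1}+\|u\|_{W^{2,p}}<\varepsilon$ such that $\tilde g=(1-u)^2g$ has a closed geodesic with a tangent vector $\varepsilon$-close to $v$, and $\sec_{\tilde g}\ge\sec_g-\varepsilon$ on every tangent plane.*
2. *If $M\subset\mathbb R^{n+1}$ is a convex hypersurface with positive definite second fundamental form, such a closed geodesic exists on another smooth hypersurface of this kind that is $\varepsilon$-close to $M$ in $C^1$.*

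Theorem A is new for $n\ge3$. By Sobolev embedding, Theorem B(1) improves Rifford's theorem from $C^1$ to $C^{1,\alpha}$ for every $\alpha<1$, and adds a one-sided bound at the $C^2$ level. It does not settle the full $C^2$ closing problem.

### Method

We use the idea of Itoh, Rouyer and Vîlcu [5]. Under a lower curvature bound, a small perturbation can flatten a space or concentrate very large positive curvature in a tiny set, and semicontinuity passes the consequences to most spaces. Here flat approximations destroy closed geodesics when $n$ is even (§2). Concentrated curvature creates closed geodesics (§3), and flattening makes them persistent when $n$ is odd (§4).

The use of generic polytopes comes from Gruber's work for $n=2$. Stability through twisted holonomy appears in [2], and persistence through local minimization in [9]. Shortening an orbit at close returns is Pugh's idea (see [7]).

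## 2. Even dimensions

We use the standard fact that intrinsic distances on $\partial K_j$ converge to those on $\partial K$ when $K_j\to K$. It follows by squeezing $K_j$ between two homothetic copies of $K$ and using nearest-point projections, which do not increase length.

For $k\ge2$, let $\mathcal F_k$ be the set of bodies admitting $\gamma:\mathbb R/\mathbb Z\to\partial K$ and $\ell\in[1/k,k]$ such that
$$\operatorname{dist}_{\partial K}(\gamma(s),\gamma(t))=\ell|s-t|\qquad\text{whenever }|s-t|\le1/k. \tag{1}$$
By Arzelà–Ascoli, $\mathcal F_k$ is closed. Every body with a closed geodesic lies in some $\mathcal F_k$. So it suffices to show that $\mathcal F_k$ has empty interior when $n$ is even.

For non-antipodal $u,v\in S^n$, let
$$R(u,v)=I-\frac{(u+v)(u+v)^{\mathsf T}}{1+u\cdot v}+2vu^{\mathsf T}.$$
This is the rotation taking $u$ to $v$ and fixing $\{u,v\}^\perp$. On $u^\perp$ it is parallel transport along the short arc from $u$ to $v$.

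**Lemma 1.** *A closed geodesic on the boundary of a polytope is a polygon that passes from facet to facet transversally through relative interiors of $(n-1)$-faces. On passing from a facet with outer normal $u$ to one with outer normal $v$, its velocity is transformed by $R(u,v)$.*

*Proof.* A shortest path meets each face in a segment, a point or the empty set. Hence the geodesic $\gamma$ is a polygon.

Suppose $\gamma(t)$ lies in the relative interior of a face $G$ with $\dim G\le n-1$. Near this point the boundary is a metric product $G\times\partial C$, where $C$ is a pointed convex cone of dimension $n+1-\dim G$. The projection of $\gamma$ to $\partial C$ is a constant-speed shortest path through the apex.

If $\dim C\ge3$, this projection is constant. Otherwise, intersect $C$ with a three-dimensional subspace containing the two rays of the path and an interior point of $C$. The resulting pointed cone has total angle less than $2\pi$, so the path can be shortened.

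Consider the times at which $\gamma$ runs locally inside a face of dimension at most $n-1$. By the product description, they form an open and closed set, on which $\gamma$ is locally straight. Since $\gamma$ is closed, this set is empty. Only transversal crossings of $(n-1)$-faces remain, and unfolding gives the last assertion. ∎

**Proof of Theorem A(1).** Call a polytope *generic* if the stereographic coordinates of all its facet normals are algebraically independent over $\mathbb Q$. Generic polytopes are dense in $\mathcal K^n$.

Let $u_1,\dots,u_s$ be the successive normals along a closed geodesic of a generic polytope, with repetitions allowed. By Lemma 1, the holonomy
$$H=R(u_s,u_1)\cdots R(u_1,u_2)$$
fixes a nonzero vector of $u_1^\perp$. Equivalently, $\det(H-I+u_1u_1^{\mathsf T})=0$. This determinant is a rational function over $\mathbb Q$ of the stereographic coordinates, so it vanishes identically. Thus:

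> $(*)$ Assign to the facets any points of $S^n$, such that consecutive points along the geodesic are not antipodal. The holonomy of the resulting closed spherical polygon fixes a nonzero tangent vector.

Suppose $\mathcal F_k$ has interior points. Then there are generic polytopes $P_j\in\mathcal F_k$ converging to a smooth strictly convex body $K$. The diameters of their facets tend to zero. After passing to a subsequence, their geodesics $\gamma_j$ from (1) converge uniformly to a closed geodesic $\gamma$ of $\partial K$.

The curve $\gamma$ covers a prime closed geodesic $q\ge1$ times, and the latter has finitely many self-intersections. Map an open arc free of self-intersections once around $\mathbb R/\mathbb Z$, and map the rest of the image of $\gamma$ to $0$. Extend this to a continuous map $f$ on a neighbourhood of the image in $\mathbb R^{n+1}$. For large $j$, the map $f\circ\gamma_j$ has degree $q$.

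Let $e_0,\dots,e_n$ be an orthonormal basis. Concatenate the spherical triangles with vertices
$$e_0,\quad e_{2i-1},\quad(\cos1)e_{2i-1}+(\sin1)e_{2i}\qquad(1\le i\le n/2).$$
The holonomy $H_0$ of this closed polygon rotates each plane $\langle e_{2i-1},e_{2i}\rangle$ through one radian. Since $n$ is even, $H_0^q$ fixes no nonzero vector of $e_0^\perp$. Parametrize the polygon by $c:\mathbb R/\mathbb Z\to S^n$, pausing for a positive time at every corner.

For each facet $F$ met by $\gamma_j$, choose $x_F\in F$ and assign to $F$ the point $c(f(x_F))$. For large $j$, consecutive values $f(x_F)$ differ by less than the length of a pause, and they wind $q$ times around the circle. Consecutive assigned points therefore lie on a common side of $c$. The resulting holonomy is conjugate to $H_0^q$, contradicting $(*)$. ∎

## 3. The closing lemma

We first insert a small horseshoe near $v$. This produces an almost closed geodesic whose length is polynomial in a parameter $N$ and whose gaps are exponentially small. We then isolate the gaps from the rest of the curve and close them.

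### 3.1 Setting

Both parts of Theorem B concern metrics
$$g_u=g-2uB+u^2B'+c_0\,du\otimes du,\qquad B\text{ positive definite}.$$
In part 1, $B=B'=g$ and $c_0=0$. In part 2 we move $x$ to $x-u(x)\nu(x)$, where $\nu$ is the outer normal. Then $B=\mathrm{II}$, $B'$ is the third fundamental form, and $c_0=1$.

For $C^1$-small $u$ we have, in the two cases respectively,
$$\sec_{g_u}(\Pi)=\sec_g(\Pi)+(1-u)^{-3}\operatorname{tr}_\Pi\nabla^2u+O(\|u\|_{C^1}),$$
$$\mathrm{II}_u=\mathrm{II}+\langle\nu,\nu_u\rangle\nabla^2u+O(\|u\|_{C^1}). \tag{2}$$
A closed connected hypersurface with $\mathrm{II}>0$ is convex, by Hadamard's theorem.

Let $\sigma$ be the geodesic with $\sigma'(0)=v$, and put $m=n-1$. Take Fermi coordinates $(t,y)\in\mathbb R\times\mathbb R^m$ along $\sigma$ for $|t|<3a$. Here $a$ is so small that $\sigma'(\pm a)$ are $\varepsilon/2$-close to $v$. Geodesics near $\sigma$ are graphs $y(t)$. We call $(y,y')$ the *state* of such a graph; it does not depend on the direction of travel. Throughout §3, $|\cdot|$ is the maximum norm.

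Call a smooth $u$ supported in this chart *$\eta$-small* if
$$\|u\|_{C^1}\le\eta,\qquad\nabla^2u\ge-\eta g,\qquad\sup_t\|\nabla^2u(t,\cdot)\|_{L^p(dy)}\le\eta.$$
A sum of $\eta$-small functions supported over disjoint $t$-intervals is $\eta$-small. By (2), it suffices to create the required closed geodesic with an $\eta$-small $u$, for arbitrarily small $\eta$.

Constants $C,c>0$ may change from line to line. They depend only on the fixed data and on the bound $q$ below. Put $\kappa=3p+4$.

### 3.2 Convex lenses

On $\mathbb R^m\times\mathbb R^m$ define *flights* and *kicks* by
$$\mathsf F_\tau(Y,P)=(Y+\tau P,P),\qquad\mathsf K_w(Y,P)=(Y,P-\nabla w(Y)),$$
where $\tau>0$, and the potential $w$ is smooth with $w(0)=0$. Write $\mathsf Q_k$ for the kick with potential $\frac k2Y\cdot Y$. A *word* is a composition of flights and kicks. Its *duration* is the sum of its flight times.

A word is *convex* if flights and kicks alternate, it begins and ends with a flight, and all its potentials are convex. It has *size at most $\Lambda$* if its duration is at most $\Lambda$, its flight times are at least $1/\Lambda$, and the derivatives of orders $1$ to $4$ of its potentials are bounded by $\Lambda$ on $\mathbb R^m$.

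**Lemma 2.** *Let $L\ge2$ and $\tau\le L$. Consider a word with at most $q$ letters, flight times at least $1/L$, and duration at most $\tau-1/L$. Suppose that, for each potential, $\nabla w(0)$ and all derivatives of orders $2$ to $4$ are bounded by $L$.*

*Then on $\{|z|\le L\}$ this word equals a convex word of duration $\tau$, with at most $C$ letters and size at most $L^C$. For fixed flight times, the new potentials depend continuously on the old ones.*

*Proof.* The $2\times2$ matrix of $\mathsf F_{2/k}\mathsf Q_k$ has trace $0$ and determinant $1$, so its fourth power is the identity. Hence
$$\mathsf K_w=(\mathsf F_{2/k}\mathsf Q_k)^3\,\mathsf F_{2/k}\,\mathsf K_{w+\frac k2Y\cdot Y}.$$
Make this replacement for every kick, with $k=CL$. For large $C$ it adds at most $1/(2L)$ to the duration. Compose on the left with $(\mathsf F_{2/k'}\mathsf Q_{k'})^4=\mathrm{id}$ and on the right with $(\mathsf Q_{k'}\mathsf F_{2/k'})^4=\mathrm{id}$, choosing $k'$ to make the duration $\tau$.

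Orbits starting in $\{|z|\le L\}$ stay in a ball of radius $R=L^C$. Fix a cutoff $\psi$ equal to $1$ for $|Y|\le1$ and supported in $|Y|<2$. Fix a smooth convex $\omega$ equal to $\frac12Y\cdot Y$ for $|Y|\le2$, with bounded derivatives of orders $1$ to $4$. Replace each potential $w+\frac k2Y\cdot Y$, including the purely quadratic ones, by
$$\psi(Y/R)\,w(Y)+kR^2\omega(Y/R).$$
The first term has Hessian $O(L)$ independently of $R$, so the sum is convex if $k/L$ was chosen large. Finally, merge adjacent letters of the same kind. ∎

Given a $g$-geodesic graph $y_0$ and a *scale* $(r,h)$, define the *scaled state* of a graph $y$ by
$$(Y,P)=\Big(\frac{y-y_0}{r},\ \frac{h(y'-y_0')}{r}\Big).$$

**Lemma 3.** *For each $q$ there is $b\ge2$ with the following property. Let $\Lambda\ge2$, and let $\Phi$ be a convex word with at most $q$ letters, size at most $\Lambda$, and duration $\tau$. Suppose*
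$$h\le\Lambda^{-b},\qquad r\le h^\kappa,\qquad\|y_0\|_{C^1}\le\Lambda^{-b},\qquad[t_0,t_0+\tau h]\subset[-2a,2a].$$
*Then there is a $\sqrt h$-small $u$, supported in*
$$\{t_0<t<t_0+\tau h,\ |y-y_0(t)|\le2rh^{-3}\},$$
*for which the geodesic transit map of $g_u$ from $t_0$ to $t_0+\tau h$, in scaled states, is within $1/\Lambda$ of $\Phi$ in $C^1(\{|z|\le\Lambda\})$. The function $u$ depends continuously on the potentials.*

*Proof.* Let $0<s_1<s_2<\dots<\tau$ be the times of the kicks and $w_i$ their potentials. Let $\varphi_\mu\ge0$ be a standard mollifier supported in $(-\mu,\mu)$, and put
$$W(s,Y)=\sum_i\varphi_\mu(s-s_i)\,w_i(Y).$$

*The model equation.* Work in a ball of radius $\Lambda^C$ containing, with a margin, all orbits of the word that start in $\{|z|\le\Lambda\}$. Consider
$$\dot Y=P,\qquad\dot P=-\nabla_YW+E(s,Y,P),\qquad\|E\|_{C^1}\le\mu. \tag{3}$$
On $[s_i-\mu,s_i+\mu]$, the variable $P$ changes by $O(\Lambda)$ and $Y$ changes by $O(\mu\Lambda^C)$. On this interval a solution of the variational equation with initial norm $1$ satisfies
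$$\sup|\delta Y|\le1+2\mu\sup|\delta P|,\qquad\sup|\delta P|\le2+C\Lambda\sup|\delta Y|.$$
For small $\mu\Lambda$, it follows that $\delta Y$ changes by $O(\mu\Lambda)$. Integrating the equations for $P$ and $\delta P$ shows that the transit map is $\mathsf K_{w_i}$ up to a $C^1$ error $\mu\Lambda^C$.

Between these intervals, the transit map is the corresponding flight up to an error of the same form. There are at most $q$ letters, and their first two derivatives are bounded by $\Lambda^C$. So we can fix $\mu=\Lambda^{-b'}$, with $b'$ depending only on $q$ and $m$, such that the time-$\tau$ map of (3) is within $1/\Lambda$ of $\Phi$ in $C^1$.

*The perturbation.* Put $\lambda=r/h$, $\rho=rh^{-3}$ and $\beta=B(\sigma'(t_0),\sigma'(t_0))$. Define
$$u(t,y)=\frac{\lambda^2}{\beta}\,\psi\Big(\frac{y-y_0(t)}{\rho}\Big)\,W\Big(\frac{t-t_0}{h},\frac{y-y_0(t)}{r}\Big).$$
Differentiate in the coordinates $(t,\,y-y_0(t))$, which are uniformly smooth. On the support, $W$ and its first two $s$-derivatives are bounded by $\Lambda^Ch^{-3}$. The derivatives of $W$ of order at most two that involve $Y$ are bounded by $\Lambda^C$.

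Hence $\|u\|_{C^1}\le\Lambda^Ch$. The Hessian of $u$ is the nonnegative block $\beta^{-1}h^{-2}\psi\,\nabla_Y^2W$ plus terms bounded by
$$\Lambda^C\Big(\frac{r}{h^2\rho}+\frac{r^2}{h^5\rho^2}+\frac r{h^3}+\frac{r^2}{h^6\rho}+\frac{r^2}{h^7}\Big)\le5\Lambda^Ch.$$
Its $L^p(dy)$ norm is at most $\Lambda^Ch^{-2}\rho^{m/p}\le\Lambda^Ch$. Thus $u$ is $\sqrt h$-small if $b$ is large.

*The geodesics.* Let $L_u(t,y,y')$ be the length Lagrangian of $g_u$. Substitute
$$t=t_0+hs,\qquad y=y_0+rY,\qquad y'=y_0'+\lambda P.$$
In the ball under consideration, the cutoff equals $1$. Put $\vartheta=h+\|y_0\|_{C^1}$.

Expand $L_0$ about $y_0$. The constant and linear terms are total derivatives, because $y_0$ is a geodesic. Since $L_0(t,0,y')=\sqrt{1+y'\cdot y'}$, the remaining terms are $\lambda^2\big(\frac12P\cdot P+O(\Lambda^C\vartheta)\big)$. Also
$$L_u-L_0=-\frac{u\,B((1,y'),(1,y'))}{L_0}+O(\Lambda^C\lambda^4h^{-2})=\lambda^2\big(-W+O(\Lambda^C\vartheta)\big).$$
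These estimates hold in $C^3$ with respect to $(s,Y,P)$, since they involve at most four derivatives of $W$.

The geodesics are therefore the extremals of $\frac12P\cdot P-W+O_{C^3}(\Lambda^C\vartheta)$. For large $b$, the Euler–Lagrange equation has the form (3). ∎

### 3.3 An almost closed geodesic

**Lemma 4.** *For every large integer $N$ there is an $o(1)$-small $u_N$, supported in $\{0<t<a/2\}$, such that $g_N:=g_{u_N}$ has two geodesic arcs as follows.*

- *The first is a graph over $[-a,a]$, whose end states $\xi_-,\xi_+$ tend to $0$ as $N\to\infty$.*
- *The second leaves $\{t=a\}$ with $t$ increasing and arrives at $\{t=-a\}$ with $t$ increasing. Its end states are within $C2^{-N}$ of $\xi_+$ and $\xi_-$ respectively.*

*Their total length is at most $N^C$.*

*Proof.* Put $\lambda=2+1/N$, $e=N^{-2}$ and $\theta=(2+e)/\lambda$. Then $\theta\le1-1/(4N)$. For $s\in\{-1,1\}^m$, consider the disjoint boxes
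$$D_s=\{|Y-s|\le\theta,\ |P|\le2\}.$$

*A baker's map.* Let $\varsigma(x)=\varsigma_0(4Nx)$, where $\varsigma_0$ is a fixed smooth function equal to $\operatorname{sign}x$ for $|x|\ge1$. Let $\varsigma$ act on vectors coordinatewise. Apply successively
$$(Y,P)\mapsto(\lambda Y,P/\lambda),\qquad(Y,P)\mapsto(Y,P+\varsigma(Y)),\qquad(Y,P)\mapsto(Y-\lambda\varsigma(P),P).$$
On $D_s$ the composition is
$$\Phi(Y,P)=\big(\lambda(Y-s),\ P/\lambda+s\big).$$
This composition is a word with boundedly many letters. Indeed, $J_\tau=\mathsf F_\tau\mathsf Q_{1/\tau}\mathsf F_\tau$ is the map $(Y,P)\mapsto(\tau P,-Y/\tau)$, and $J_1^{-1}=J_1^3$. The first map above is $J_\lambda J_1^3$, the second is a kick, and the third is a kick conjugated by $J_1$.

Apply Lemma 2. Then apply Lemma 3 on $2N$ consecutive intervals starting at $t=0$, with $y_0=0$, $\Lambda$ a sufficiently large fixed power of $N$, $h=\Lambda^{-b}$ and $r=h^\kappa$. The intervals have total length at most $2N\Lambda h=o(1)$. This defines $u_N$. On each $D_s$, the successive transit maps are $\Phi+E^i$, $0\le i<2N$, where $E^i=(E^i_1,E^i_2)$ has supremum norm and Lipschitz constant at most $e$.

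Call an orbit $z^i=(Y^i,P^i)$, $0\le i\le2N$, *admissible* if $|Y^{2N}|\le2$ and $z^i\in D_{s^i}$ for some symbols $s^0,\dots,s^{2N-1}$.

*Existence of orbits.* The symbols, and $P^0,Y^{2N}\in[-2,2]^m$, can be prescribed arbitrarily. Indeed, the orbit equations read
$$Y^i=s^i+\frac{Y^{i+1}-E^i_1(z^i)}\lambda,\qquad P^{i+1}=s^i+\frac{P^i}\lambda+E^i_2(z^i).$$
Their right sides define a continuous self-map of $\prod_iD_{s^i}$, and Brouwer's theorem applies.

*Cone estimates.* We have $\lambda-e\ge2$ and $1/\lambda+e\le1/2$. For two orbits with the same symbol at step $i$, this gives:

- If $|\Delta P^i|\le|\Delta Y^i|$, the same holds at step $i+1$, and $2|\Delta Y^i|\le|\Delta Y^{i+1}|\le(\lambda+e)|\Delta Y^i|$.
- If $|\Delta Y^i|\le|\Delta P^i|$, then $|\Delta P^{i+1}|\le\frac12|\Delta P^i|$.

*Recurrence.* Let $A$ be the compact set of initial states of admissible orbits. Fix $P^0$ and one of the $2^{2Nm}$ symbol sequences. By the first estimate, the map $Y^0\mapsto Y^{2N}$ is $(\lambda+e)^{2N}$-Lipschitz on the corresponding slice of $A$. Its image is $[-2,2]^m$. Hence
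$$\operatorname{vol}A\ge\Big(\frac2{\lambda+e}\Big)^{2Nm}\ge c.$$
In unscaled states, $A$ therefore has Liouville flux at least $c\,r^m(r/h)^m\ge N^{-C}$ through $\{t=0\}$.

The unit tangent bundles of the metrics $g_N$ have bounded volume. If no geodesic from $A$ returns to $A$ within time $T$, the flow maps $A\times[0,T]$ injectively, and so $T\le N^C$. Thus some geodesic starts along an admissible orbit $\tilde z$ and, within time $N^C$, returns to the start of an admissible orbit $z$.

*Splicing.* Take an admissible orbit $\hat z$ that shares $P^0$ and the first $N$ symbols with $z$, and shares $Y^{2N}$ and the last $N$ symbols with $\tilde z$.

Compare $\hat z$ with $z$. The first estimate and $|\Delta Y^N|\le4$ give $|\hat z^0-z^0|\le4\cdot2^{-N}$.

Compare $\hat z$ with $\tilde z$. For $N\le i<2N$ we have $|\Delta Y^i|\le|\Delta P^i|$, since otherwise the first estimate would give $\Delta Y^{2N}\ne0$. The second estimate now gives $|\hat z^{2N}-\tilde z^{2N}|\le4\cdot2^{-N}$.

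Extend $\hat z$ over $[-a,a]$ to obtain the first arc. The second is the part of the returning geodesic from its first crossing of $\{t=a\}$ to its last crossing of $\{t=-a\}$. Outside the $2N$ intervals the metric is $g$, so passing to $t=\pm a$ multiplies the errors by at most a constant. ∎

### 3.4 Steering two geodesics

A curve may pass extremely close to itself in the opposite direction, and such a passage cannot be used as a shortcut. We must therefore steer two geodesics at once, however close together they are.

**Lemma 5.** *There are $\varepsilon_0,C_1>0$ with the following property. Suppose $H\le\varepsilon_0$, $R\le H^\kappa$, and $I=[t_0-C_1H,t_0+C_1H]\subset[-2a,2a]$. Let $y_*$ be a $g$-geodesic graph with $\|y_*\|_{C^1}\le\varepsilon_0$. Let $y_1^-\ne y_2^-$ and $y_1^+\ne y_2^+$ be $g$-geodesic graphs within $\varepsilon_0R$ of $y_*$ in $C^1$.*

*Then there is a $\sqrt H$-small $u$, supported in $\{t\in I,\ |y-y_*|\le3RH^{-3}\}$, such that for $i=1,2$ the $g_u$-geodesic equal to $y_i^-$ before $I$ equals $y_i^+$ after $I$.*

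*Proof. One step.* Let
$$\mathcal C=\{(z,z'):\ |z|,|z'|\le10,\ |z-z'|\ge1/4\}.$$
We claim that any pair of scaled states in $\mathcal C$ can be carried exactly to any other in time $h$, by a perturbation as in Lemma 3. This holds whenever $r\le h^\kappa$ and both $h$ and $\|y_0\|_{C^1}$ are below a fixed constant.

Choose $s_1,s_2\in(0,1/4)$ so that the two source positions are distinct after flying forward for time $s_1$, and the two target positions are distinct after flying backward for time $s_2$. The gradient of a quadratic polynomial can be prescribed at two distinct points, with coefficients depending continuously on the data. Hence a word
$$\mathsf F_{s_2}\mathsf K_{w_2}\mathsf F_{1/4}\mathsf K_{w_1}\mathsf F_{s_1}$$
with quadratic $w_1,w_2$ carries the source to the target. The same $s_1,s_2$ work for nearby data.

By compactness and Lemma 2, there are uniform constants $\alpha>0$ and $\Lambda\ge\max(10,1/\alpha)$ such that a continuous family of convex words, of duration $1$ and size at most $\Lambda$, carries the source to each point of the closed $\alpha$-ball about the target. Realize this family by Lemma 3. The actual end pair is a continuous function on that ball, within $\alpha$ of the identity. By Brouwer's theorem it attains the centre. This proves the claim.

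*Changing scale.* Put $r_j=2^{-j}R$ and $h_j=2^{-j/\kappa}H$, and let $t_j=t_{j-1}-h_j$ for $j\ge1$. Then
$$r_j\le h_j^\kappa,\qquad r_jh_j^{-3}\le RH^{-3},\qquad\sum_jh_j\le CH.$$
Let $\Delta=y_2^--y_1^-$ and
$$n_j=r_j^{-1}\max\big(|\Delta(t_j)|,\ h_j|\Delta'(t_j)|\big).$$
We have $n_0<1$. Since $|\Delta''|\le C(|\Delta|+|\Delta'|)$, we have $n_j\le5n_{j-1}$. Since $(\Delta,\Delta')$ never vanishes, $n_j\to\infty$. Hence $1\le n_J\le5$ for some $J\ge1$.

Use $y_1^-$ as the reference geodesic. For $j=J,J-1,\dots,1$, apply the claim on $[t_j,t_{j-1}]$ at scale $(r_j,h_j)$, with target pair $(0,(e_1,0))$. At the next scale this pair reads $(0,(e_1/2,0))$, which lies in $\mathcal C$.

Perform the mirror construction to the right of $t_0+H$, with reference $y_1^+$. The resulting pairs at $t_0$ and $t_0+H$ both lie in $\mathcal C$ at scale $(R,H)$ relative to $y_*$. One more step joins them. ∎

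### 3.5 Proof of Theorem B

Take $g_N$ from Lemma 4, and let $T=N^C\ge N$ bound the total length of its two arcs. Call the sections $\{t=\pm a\}$ the *gates*.

For small $R$, an *$R$-chain* is a nonempty finite cyclic sequence of nonconstant $g_N$-geodesic arcs such that:

- every end of an arc lies on a gate, with state at distance less than $R$ from the corresponding $\xi_\pm$;
- at each junction, the two ends lie on the same gate and the two arcs leave it on opposite sides.

Arcs may be traversed in either direction. A *pass within $R$* is a junction, or a crossing of a gate in the interior of an arc, whose states are at distance less than $R$ from $\xi_\pm$.

**Step 1: isolating the junctions.** Put $R_j=C2^{-N}T^{10j}$, and let $\ell_j$ be the infimum of the lengths of $R_j$-chains. Lemma 4 gives $\ell_0\le T$. For $j=O(\log T)$ and large $N$ we have $R_j\le2^{-N/2}$, and hence $\ell_j\ge a/4$. So there is $j=O(\log T)$ with $\ell_{j+2}>\frac34\ell_j$. Choose an $R_j$-chain of length less than $\frac32\ell_j<2\ell_{j+2}$.

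At each gate this chain has at most two passes within $R_{j+2}$. To see this, cut it at all such passes through that gate. A piece with one end on each side of the gate is itself an $R_{j+2}$-chain. The pieces with both ends on the left are as numerous as those with both ends on the right, and one of each kind together form an $R_{j+2}$-chain. Three or more pieces would therefore give at least two $R_{j+2}$-chains, contradicting the length bound.

Consequently, at each gate carrying a junction there is $\delta\in\{R_j,R_{j+1}\}$ such that one or two passes are within $\delta$, and no other pass is within $\delta T^{10}$. Cut the arcs at these one or two passes and regard them as junctions.

We may assume that two ends on the same side of a gate have distinct states. For two ends of one arc this is automatic, since a geodesic cannot return to its initial point with the opposite velocity. For ends of different arcs, perturb the initial states of the arcs independently and arbitrarily slightly. Afterwards, no other pass is within $\delta T^{10}/2$.

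**Step 2: a free window.** Fix a gate $\{t=t_*\}$ carrying a junction. Let $y_*$ be the $g$-geodesic with the corresponding state $\xi_\pm$. Put $\rho=\delta T^8$ and consider the tube
$$\mathcal T=\{t_*<t<t_*+a/4,\ |y-y_*(t)|\le\rho\}.$$
One or two arcs leave the junctions to the right. Call their initial portions over this interval the *strands*.

Along the rest of the chain, parametrized by arclength $s$, put $f=y-y_*(t)$. At every point in $\mathcal T$,
$$|\dot f|\ge c\,\delta T^{10}.$$
Otherwise, following the arc towards decreasing $t$ would give a pass within $\delta T^{10}/2$, and the point would belong to a strand.

Since $f=0$ is a geodesic, the geodesic equation in the coordinates $(t,f)$ gives $|\ddot f|\le C(|f|+|\dot f|)$. So if the rest of the chain is in $\mathcal T$ at time $s_0$, then
$$|f(s)|\ge\tfrac12|\dot f(s_0)|\,|s-s_0|-\rho$$
along the same arc, for $|s-s_0|$ below a fixed constant.

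Divide the rest of the chain into at most $CT$ pieces shorter than this constant. Each piece meets $\mathcal T$ only over a $t$-interval of length at most $C\rho/(\delta T^{10})=CT^{-2}$. Hence there is a $t$-interval of length at least $c/T$ over which $\mathcal T$ meets only the strands.

**Step 3: closing.** Inside this interval apply Lemma 5 with $H=T^{-2}$ and $R=\delta T$. Take the $y_i^+$ to be the strands, and the $y_i^-$ to be the continuations of the corresponding arcs arriving from the left. If there is only one strand, add an arbitrary nearby second geodesic on each side.

These graphs are within $C\delta\le\varepsilon_0R$ of $y_*$. Also $R\le H^\kappa$, because $\delta\le2^{-N/2}$. The support of the perturbation has radius at most $3\delta T^7<\rho$, so it misses the rest of the chain.

Do this at each gate carrying a junction. The perturbations and $u_N$ are supported over disjoint $t$-intervals, so their sum $u$ is $o(1)$-small. The chain has become a closed geodesic of $g_u$. It crosses a gate with state tending to $0$. With a suitable orientation, it therefore has a tangent vector $\varepsilon$-close to $v$ when $N$ is large. ∎

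## 4. Odd dimensions

Now let $n\ge3$ be odd, and let $|\cdot|$ be the Euclidean norm. An *ovaloid* is a smooth closed convex hypersurface with $\mathrm{II}>0$.

For a closed curve $c$ in $\mathbb R^{n+1}$ with $c'\wedge c''\neq0$, put $E_c=\{c',c''\}^\perp$. Call a section $V$ of $E_c$ parallel if $V'\perp E_c$. Call $c$ *twisted* if the resulting holonomy $H_c$ does not have eigenvalue $1$. For a geodesic of an ovaloid, $H_c$ is the Levi-Civita holonomy on its normal bundle.

**Lemma 6.** *An ovaloid $S$ with a prime closed geodesic $\gamma$ can be $C^\infty$-approximated, together with $\gamma$, by ovaloids with simple twisted closed geodesics.*

*Proof. Making $\gamma$ simple.* Near each multiple point, replace the branches by nearby pairwise disjoint geodesic arcs. This is possible because geodesics meeting a given arc depend on $n$ parameters, while all geodesics depend on $2n-2>n$ parameters. Join the new arcs back to $\gamma$ over fixed subarcs that avoid the multiple points.

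This gives a simple curve $c$ close to $\gamma$, which we parametrize by arclength. Its geodesic curvature vector $k_g$ is $C^\infty$-small and is supported over those subarcs. Choose a $C^\infty$-small $u$, supported near them, with
$$u=0,\qquad\nabla u=-k_g/\mathrm{II}(c',c')\qquad\text{along }c.$$
The hypersurface $\{x-u(x)\nu(x)\}$ contains $c$. Its normal along $c$ is proportional to $\nu+\nabla u$, and hence to $c''=k_g-\mathrm{II}(c',c')\nu$. So $c$ is a geodesic on it. We may now assume that $\gamma$ is simple.

*Every nearby space curve is a geodesic of a nearby ovaloid.* Let $c$ be $C^\infty$-close to $\gamma$. Choose rotations $O(t)$, $C^\infty$-close to the identity, taking the unit tangent and principal normal of $\gamma$ to those of $c$. The map
$$\gamma(t)+w\mapsto c(t)+O(t)w\qquad(w\perp\gamma'(t))$$
is close to the identity on a fixed tubular neighbourhood. Cut it off to obtain a diffeomorphism of $\mathbb R^{n+1}$ close to the identity. The image of $S$ has tangent space $\mathbb Rc'\oplus E_c$ along $c$, so $c$ is a geodesic on it.

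It remains to approximate $\gamma$ by twisted curves.

*One twisted curve.* Identify $\mathbb R^{n+1}$ with $\mathbb C^q$. Let $A=\operatorname{diag}(i,2i,\dots,qi)$ and $x=(1,\dots,1)$, and put $c_1(t)=e^{tA}x$ for $t\in\mathbb R/2\pi\mathbb Z$. Let $w=Ax$, and let $\Pi$ be the orthogonal projection onto $E=\{w,Aw\}^\perp$. Then
$$H_{c_1}=\exp(-2\pi\,\Pi A|_E).$$
Regard $A$ as a real operator and complexify. If $H_{c_1}$ has eigenvalue $1$, then $\Pi Az=ikz$ for some nonzero $z\in E\otimes\mathbb C$ and some integer $k$ with $|k|\le q$. Both $z$ and $Az$ are orthogonal to $w$, so
$$(A-ik)z=\beta Aw$$
for a scalar $\beta$.

If $k=0$, then $z=\beta w$, contradicting $z\perp w$. If $k\ne0$, then $ik$ is a simple eigenvalue of the skew operator $A$, and both $w$ and $Aw$ have nonzero components along its eigenline. This forces $\beta=0$. Then $z$ spans that eigenline, again contradicting $z\perp w$. So $c_1$ is twisted.

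*Approximation.* Parametrize $\gamma$ on $\mathbb R/2\pi\mathbb Z$, and put $c_\tau=(1-\tau)\gamma+\tau c_1$. Linearly dependent pairs of vectors in $\mathbb R^{n+1}$ have codimension $n>2$. So, after adding a generic small term $a\cos t+b\sin t$ to $c_1$, we have $c_\tau'\wedge c_\tau''\ne0$ for all $t$ and all $\tau\in[0,1]$. The curve $c_1$ remains twisted.

Parallel sections solve $V'=\Pi_\tau'V$, where $\Pi_\tau(t)$ projects onto $E_{c_\tau}(t)$. Hence $\det(H_{c_\tau}-I)$ is analytic in $\tau$. It is nonzero at $\tau=1$, and therefore for arbitrarily small $\tau>0$. ∎

**Lemma 7.** *Let $\gamma$ be a simple twisted closed geodesic of an ovaloid $\partial K$. Arbitrarily close to $K$ there is a body $K'$ with the following property. Whenever $K_j\to K'$ in $\mathcal K^n$, the boundaries $\partial K_j$ have, for large $j$, simple closed geodesics converging to $\gamma$ uniformly, with velocities converging in $L^2$.*

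*Proof. Flattening.* Parametrize $\gamma$ by arclength, and let $\ell$ be its length. Along $\gamma$ define
$$Q(X)=\mathrm{II}(X,X)-\frac{\mathrm{II}(\gamma',X)^2}{\mathrm{II}(\gamma',\gamma')}.$$
Then $0\le Q\le\mathrm{II}$, and $\gamma'$ lies in the kernel of $Q$.

Fix a small $\eta>0$, and then $\delta\ll\eta$. Take a logarithmic cutoff $0\le\chi\le1$, equal to $1$ near $0$ and supported in $[0,\delta)$, with $|x\chi'(x)|+|x^2\chi''(x)|\le\delta$. In Fermi coordinates along $\gamma$, put
$$u=-\tfrac12(1-\eta)\,\chi(|y|)\,Q_t(y).$$
By (2),
$$\mathrm{II}_u=\mathrm{II}-(1-\eta)\chi Q+O(\delta)\ge\eta\,\mathrm{II}-O(\delta)>0.$$
So $u$ defines an ovaloid $\partial K'$ close to $\partial K$.

Since $u$ and $du$ vanish along $\gamma$, the curve $\gamma$ is a geodesic of $\partial K'$ with the same holonomy $H$. By the Gauss equation, the curvature of $\partial K'$ along $\gamma$ satisfies
$$\langle R(y,\gamma')\gamma',y\rangle=\eta\,\mathrm{II}(\gamma',\gamma')\,Q(y).$$

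*A length inequality.* Use Fermi coordinates of $\partial K'$ with a parallel frame, so that $(t+\ell,y)$ is identified with $(t,Hy)$. The metric $g'$ has coefficients
$$g'_{tt}=1-\langle R(y,\gamma')\gamma',y\rangle+O(|y|^3),\qquad g'_{ti}=O(|y|^2),\qquad g'_{ij}=\delta_{ij}+O(|y|^2).$$
On a sufficiently thin closed tube $\Omega$ about $\gamma$, it follows that
$$g'\ge(1-C\eta|y|^2)\big(dt^2+\tfrac12|dy|^2\big),$$
with $C$ independent of $\eta$. Since $\gamma$ is twisted, $|Hy-y|\ge c|y|$, also independently of $\eta$.

Consider a loop in $\Omega$ that winds $k$ times around the tube and has $\max|y|=b$. Its length is at least $(1-C\eta b^2)|k|\ell$. If $k=1$, lift it starting from a point where $|y|=b$. For $\eta$ small this gives
$$\text{length}\ge(1-C\eta b^2)\sqrt{\ell^2+c^2b^2/2}\ \ge\ \ell+c'b^2, \tag{4}$$
with $c'>0$.

*Persistence.* Let $K_j\to K'$, and put the origin inside $K'$. The gauge function of $K'$ is $C^1$ away from the origin, so the subgradients of the gauges of $K_j$ converge uniformly to its gradient there. Hence the radial projections $\pi_j:\partial K'\to\partial K_j$ tend to the identity and are $(1+o(1))$-bi-Lipschitz.

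Let $\gamma_j$ be a shortest loop of winding number $1$ in $\pi_j(\Omega)$. Its length is at most $\ell+o(1)$. By (4), its length tends to $\ell$, and $\max|y|\to0$ along $\pi_j^{-1}\gamma_j$. So for large $j$ it lies in the interior of $\pi_j(\Omega)$, and it is a closed geodesic.

A self-intersection would split $\gamma_j$ into two shorter loops whose winding numbers sum to $1$. By minimality neither has winding number $1$. One would then have winding number at least $2$ and be too long. Thus $\gamma_j$ is simple.

Parametrize all the loops with constant speed on $\mathbb R/\mathbb Z$, with $\gamma_j(0)\to\gamma(0)$. Any uniform limit of the $\gamma_j$ is an $\ell$-Lipschitz loop of degree one in the image of $\gamma$, so it equals $\gamma$. The velocities converge weakly in $L^2$, and their norms converge. Hence they converge strongly. ∎

**Proof of Theorem A(2).** For an open set $O\subset\mathbb R^{n+1}\times S^n$, consider the bodies whose boundary has a unit-speed simple closed geodesic with $(\gamma(t),\gamma'(t))\in O$ for some $t$. Let $\mathcal G_O$ be the interior of this set of bodies.

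Suppose $\partial K$ is $C^1$ and its unit tangent bundle meets $O$. We claim that $K\in\overline{\mathcal G_O}$.

Approximate $\partial K$ by ovaloids. Their normals converge, so their unit tangent bundles eventually meet $O$. Theorem B(2) and Lemma 6 then give an ovaloid, arbitrarily close to $\partial K$, with a simple twisted closed geodesic having a velocity vector in $O$. The body $K'$ supplied by Lemma 7 belongs to $\mathcal G_O$. This proves the claim.

Taking $O=\mathbb R^{n+1}\times S^n$ gives the open dense set in the theorem.

Now let $O$ range over a countable base. The boundary of each open set $\mathcal G_O$ is nowhere dense. Hence most $K$ have $C^1$ boundary and lie in none of the sets $\partial\mathcal G_O$. By the claim, such a $K$ belongs to $\mathcal G_O$ whenever its unit tangent bundle meets $O$. This is the asserted density. ∎
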